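\documentclass[11pt]{article}
\usepackage[top=2cm, bottom=2cm, left=2cm, right=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}

\title{Multiple curves and the resampling property:\\ a characterization of SLE}
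\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Multichordal Schramm-Loewner evolution (SLE) is defined by asking that each curve, given the others, is a chordal SLE in the remaining domain. We replace SLE in this definition by an arbitrary conformally invariant law on simple chords. We prove that the multiple curves exist for all polygons and link patterns only when this law is $\SLE_\kappa$ with $\kappa\in[0,4]$. No domain Markov property, absolute continuity or moment bound is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

This article determines which random simple curves can occur as multiple interfaces. In the usual lattice models, the law of one interface given all the others is the law of a single interface in the domain left to it. This resampling property has become the standard definition of multiple SLEs~\cite{MS16b, PW19, BPW21}. It is the starting point of Huang, Wu and Yang~\cite{HWY}, who show that the resulting curves are driven by a Doob transform of Dyson Brownian motion. All these works assume that a single interface is an SLE. We show that this assumption is redundant.

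A $p$-polygon $(\Omega;x_1,\ldots,x_p)$ is a Jordan domain of the Riemann sphere with $p$ distinct boundary points in counterclockwise order. A chord of $(\Omega;x,y)$ is a simple curve in $\overline\Omega$ that joins $x$ and $y$ and meets $\partial\Omega$ nowhere else. We identify a chord with its range, and we use the Borel $\sigma$-field of the Hausdorff metric. A link pattern is a non-crossing pairing of $\{1,\ldots,2n\}$. We call $\{\{1,2\},\{3,4\},\ldots,\{2n-1,2n\}\}$ the unnested link pattern.

A \emph{conformally invariant chord law} $\PP$ is a family of probability measures $\PP(\Omega;x,y)=\PP(\Omega;y,x)$ on chords that conformal maps carry to one another. It amounts to one law on chords of the upper half-plane $(\HH;0,\infty)$ that is invariant under dilations and under $z\mapsto-1/z$. There are very many such laws. For instance, if $\theta$ is any continuous stationary process with values in $(0,\pi)$ such that $\pi-\theta(-\,\cdot)$ has the law of $\theta$, then the curve $s\mapsto e^{s+\ii\theta(s)}$ gives one. Mixtures of $\SLE_\kappa$ over $\kappa\le4$ give others.

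\begin{definition}[Multichordal version]\label{def::multi}
Let $\PP$ be a conformally invariant chord law. Fix a $2n$-polygon $(\Omega;x_1,\ldots,x_{2n})$ and a link pattern $\alpha=\{\{a_1,b_1\},\ldots,\{a_n,b_n\}\}$. A multichordal version of $\PP$ is a law on disjoint chords $(\gamma^1,\ldots,\gamma^n)$, with $\gamma^j$ joining $x_{a_j}$ and $x_{b_j}$, that has the following resampling property. For every $j$, given the other $n-1$ chords, $\gamma^j$ has law $\PP(\Omega_j;x_{a_j},x_{b_j})$, where $\Omega_j$ is the component of their complement in which $\gamma^j$ runs.
\end{definition}

We obtain three conclusions.
\begin{itemize}
\item The only conformally invariant chord laws with multichordal versions in all polygons are the $\SLE_\kappa$ with $\kappa\in[0,4]$ (Theorem~\ref{thm::main}). The domain Markov property and the link with Dyson Brownian motion are therefore consequences of resampling (Corollary~\ref{cor::Dyson}).
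\item We classify pairs of conformally invariant random hulls that can be resampled given each other. The two hulls may have different laws and need not be bounded by curves. Unless both are deterministic, they are bounded by $\SLE_\kappa(\rho_1)$ and $\SLE_\kappa(\rho_2)$ with the same $\kappa\le4$ (Theorem~\ref{thm::hulls}).
\item The main step is that resampling creates a central charge: it forces the boundary perturbation formula with Brownian loop measure (Proposition~\ref{prop::charge}).
\end{itemize}

\subsection{Characterization of SLE}

By $\SLE_0$ we mean the hyperbolic geodesic.

\begin{theorem}\label{thm::main}
Fix a conformally invariant chord law $\PP$. The following are equivalent.
\begin{enumerate}
\item[(1)] $\PP$ is chordal $\SLE_\kappa$ for some $\kappa\in[0,4]$.
\item[(2)] $\PP$ has a multichordal version for every $n$, every $2n$-polygon and every link pattern.
\item[(3)] For infinitely many $n$, there is a $2n$-polygon in which $\PP$ has a multichordal version with the unnested link pattern.
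\end{enumerate}
\end{theorem}

The implication (1)$\Rightarrow$(2) is known: see~\cite{KL07, PW19} for $\kappa\in(0,4]$ and~\cite{PW24} for $\kappa=0$. The new statement is (3)$\Rightarrow$(1). It should not be confused with the uniqueness theorems of~\cite{MS16b, BPW21}, which take $\PP=\SLE_\kappa$ as given and show that it has only one multichordal version for each polygon and link pattern. Combining Theorem~\ref{thm::main} with that uniqueness and with~\cite[Theorem~1.2]{HWY} gives the following at once.

\begin{corollary}\label{cor::Dyson}
Suppose that $\PP$ is not deterministic and satisfies (3). Then $\PP$ has the domain Markov property, and all its multichordal versions are multichordal $\SLE_\kappa$ for one $\kappa\in(0,4]$. In $\HH$, under the common-time parameter of~\cite{HWY}, their driving functions are Doob transforms of Dyson Brownian motion with $\beta=8/\kappa\ge2$.
\end{corollary}

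The earlier characterizations of SLE that we know are of two kinds. Those of the first kind assume a Markov property. This is the case for Schramm's theorem~\cite{Sch00}, for its extensions~\cite{MS16b, Wu20}, and for Dub\'edat's commutation relations~\cite{Dub07}, whose solution spaces are classified in~\cite{CHW26}. The theorem of Sheffield and Werner on loop ensembles~\cite{SW12} assumes a Markov property under restriction to arbitrary simply connected subdomains.

Those of the second kind prescribe how the law changes when the domain is perturbed~\cite{LSW03, KS07, BJ24, CG25}. Benoist~\cite{Ben16} asked, for loop measures, why this change should be given by Brownian loop measure. Maibach and Peltola~\cite{MP26} address that question for Radon-Nikodym derivatives that are smooth on analytic configurations.

Theorem~\ref{thm::main} is of neither kind. Definition~\ref{def::multi} never conditions on a part of a curve, and it does not ask any two measures to be absolutely continuous. A closer analogue is the Darmois-Skitovich theorem, see~\cite{KLR73}. It implies that if $X-uY$ is independent of $Y$ and $Y-vX$ is independent of $X$, with $uv\notin\{0,1\}$, then $(X,Y)$ is Gaussian. In our setting, mapping out a curve takes the place of subtraction, and SLE takes the place of the Gaussian law.

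\subsection{Classification of commuting hulls}

Write $I=[-1,1]$. A \emph{hull} is a compact connected set $K\subset\HH\cup\R$ such that $K\cap\R=I$, $K\ne I$, and $\HH\setminus K$ is connected. The set $\K$ of hulls carries the Hausdorff metric and is a standard Borel space. Put $\rad(K)=\max_{z\in K}|z|\ge1$. A \emph{lens} is a hull bounded by $I$ and a circular arc. Let $\mathcal M$ be the group of conformal automorphisms of $\HH$ that fix $-1$ and $1$. An \emph{invariant law} is a probability measure on $\K$ that is preserved by $\mathcal M$.

An \emph{obstacle} is a closed set $A\subset\HH\cup\R\cup\{\infty\}$, disjoint from $I$, such that $\HH\setminus A$ is a simply connected domain. Let $\psi_A:\HH\to\HH\setminus A$ be the conformal map that fixes $-1,0,1$. It extends analytically across $I$, and it maps $\K$ bijectively onto the set of hulls that avoid $A$. For an invariant law $\mu$, the corresponding law in $\HH\setminus A$ is
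\[\mu^A:=(\psi_A)_*\mu.\]
Any other conformal map from $\HH$ onto $\HH\setminus A$ that fixes $\pm1$ gives the same measure.

For $\eps\in(0,1)$, consider the involution $J_\eps(z)=-1/(\eps z)$ of $\HH$. Every $4$-polygon can be mapped onto $\HH$ so that two given opposite sides become $I$ and $J_\eps I$ for some $\eps$. We write a hull attached to the second side as $J_\eps L$ with $L\in\K$. It is an obstacle, at distance $1/(\eps\,\rad(L))$ from the origin.

\begin{definition}[Commuting hulls]\label{def::commute}
Let $\mu_1,\mu_2$ be invariant laws. An $\eps$-coupling is a law $\QQ$ on pairs $(K,L)\in\K^2$ under which $K$ given $L$ has law $\mu_1^{J_\eps L}$, and $L$ given $K$ has law $\mu_2^{J_\eps K}$. We say that $\mu_1$ and $\mu_2$ commute if, for every $\delta>0$, there are $\eps\in(0,1)$ and an $\eps$-coupling $\QQ$ with
\begin{equation}\label{eqn::apart}
\QQ[\eps\,\rad(L)\le\delta]>0.
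\end{equation}
\end{definition}

The marginals of $\QQ$ are not prescribed, and the probability in~\eqref{eqn::apart} may be arbitrarily small. If $\mu_2$ charges the hulls inside every neighborhood of $I$, then~\eqref{eqn::apart} holds for every $\eps$-coupling with $\eps<\delta$.

For $\kappa\in(0,4]$ and $\rho>-2$, consider $\SLE_\kappa(\rho)$ in $(\HH;-1,1)$ with its force point immediately to the right of $-1$, see~\cite{LSW03, MS16a}. Denote by $\mu_{\kappa,\rho}$ the law of the hull enclosed by this curve and $I$.

\begin{theorem}\label{thm::hulls}
Suppose that the invariant laws $\mu_1$ and $\mu_2$ commute. Then one of the following holds.
\begin{itemize}
\item Each of $\mu_1,\mu_2$ is the Dirac mass at a lens.
\item There are $\kappa\in(0,4]$ and $\rho_1,\rho_2>-2$ such that $\mu_1=\mu_{\kappa,\rho_1}$ and $\mu_2=\mu_{\kappa,\rho_2}$.
\end{itemize}
Conversely, every pair of the second type commutes.
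\end{theorem}

\subsection{Central charge from resampling}

For a hull $K$ and an obstacle $A$ disjoint from it, let $\mm(K,A)<\infty$ be the Brownian loop measure~\cite{LW04} of the loops in $\HH$ that meet both sets. Put
\[q(A)=\frac{1}{\psi_A'(-1)\psi_A'(1)}\in(0,1].\]
This is the probability that a Brownian excursion in $(\HH;-1,1)$ avoids $A$, see~\cite{Vir03} and~\cite[Proposition~4.1]{LSW03}. For $\cc,h\in\R$, we call an invariant law $\mu$ a \emph{$(\cc,h)$-restriction measure} if, for every obstacle $A$,
\begin{equation}\label{eqn::restriction}
q(A)^{h}\,\mu^A(\ud K)=Z(K,A)\,\mu(\ud K),\qquad\text{where }Z(K,A):=\one_{\{K\cap A=\emptyset\}}\exp\Big(\frac{\cc}{2}\mm(K,A)\Big).
\end{equation}
We use the known fact that $\mu_{\kappa,\rho}$ is such a measure for all $\kappa\in(0,4]$ and $\rho>-2$, with
\begin{equation}\label{eqn::ch}
\cc=\frac{(6-\kappa)(3\kappa-8)}{2\kappa},\qquad h=\frac{(\rho+2)(\rho+6-\kappa)}{4\kappa};
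\end{equation}
see~\cite{LSW03, Dub05, WW13} and~\cite[Section~6.2.1]{Qia21}. Note that~\eqref{eqn::ch} is a bijection from $(0,4]\times(-2,\infty)$ onto $(-\infty,1]\times(0,\infty)$.

\begin{proposition}\label{prop::charge}
Suppose that the invariant laws $\mu_1$ and $\mu_2$ commute and are not both Dirac masses. Then there are $\cc,h_1,h_2\in\R$ such that $\mu_j$ is a $(\cc,h_j)$-restriction measure for $j=1,2$.
\end{proposition}

Here is the idea. When $\eps$ is small, each hull deforms the domain of the other along one fixed vector field, by an amount of order $\eps^2$ times its own capacity. We compute one correlation to order $\eps^2$ twice, conditioning first on $K$ and then on $L$. The two answers agree only if both laws satisfy an integration by parts formula with a common constant, and this constant is the central charge.

To pass from Proposition~\ref{prop::charge} to Theorem~\ref{thm::hulls}, we need to know the restriction measures for all real parameters.

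\begin{proposition}\label{prop::classification}
Fix $\cc,h\in\R$ and let $\mu$ be a $(\cc,h)$-restriction measure. Then $\cc\le1$ and $h>0$, and $\mu=\mu_{\kappa,\rho}$ with $(\kappa,\rho)$ given by~\eqref{eqn::ch}.
\end{proposition}

We do not claim the uniqueness part as new. It is due to Lawler, Schramm and Werner~\cite{LSW03} for $\cc=0$, to Cai and Gao~\cite{CG25} for $\cc\in(0,1]$, and to Cai~\cite{Cai26} for $\cc\in[-2,0)$; see also the recent work of Xie~\cite{Xie26} on this problem. Since Proposition~\ref{prop::charge} gives no bound on $\cc$ or $h_j$, we include a short proof that covers every case.

The article is arranged as follows. Section~\ref{sec::Ward} derives the integration by parts formula, which we call the Ward identity. Identities of this type were deduced from restriction properties in~\cite{FW03, CP14, GQW24, BJ24}. In Section~\ref{sec::charge} we go in the opposite direction and prove Proposition~\ref{prop::charge}, using the approximation of obstacles by slits as in~\cite{LSW03}. Section~\ref{sec::classification} proves Proposition~\ref{prop::classification} and Theorem~\ref{thm::hulls}. There we insert random obstacles into~\eqref{eqn::restriction}, a device used with loop-soup clusters in~\cite{CG25} and with other random sets in~\cite{Cai26}. Section~\ref{sec::main} proves Theorem~\ref{thm::main}.

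\section{Ward identity}
\label{sec::Ward}

\subsection{Preliminaries on hulls}

We write $\mu[F]$ for $\int F\,\ud\mu$, and $\K_R=\{K\in\K:\rad(K)<R\}$ for $R>1$. A function on $\K$ has \emph{bounded support} if it vanishes outside some $\K_R$.

\paragraph*{Half-plane capacity.}
For $K\in\K$, let $g_K:\HH\setminus K\to\HH$ be the conformal map with $g_K(z)=z+a(K)/z+O(|z|^{-2})$ at infinity. With $r=\rad(K)$, we have $0<a(K)\le r^2$ and
\begin{equation}\label{eqn::Nevanlinna}
g_K^{-1}(\zeta)=\zeta-\int\frac{\sigma_K(\ud x)}{\zeta-x},
\end{equation}
where $\sigma_K$ is a positive measure on $[-2r,2r]$ of mass $a(K)$; see~\cite[Section~3.4]{Law05} for background. The function $a$ is continuous on $\K$ by Carath\'eodory's kernel theorem. Put $\iota(z)=-1/z$. Since $\iota\circ g_K\circ\iota(z)=z-a(K)z^3+O(z^4)$, the Schwarzian derivative $\mathcal S$ satisfies
\begin{equation}\label{eqn::Schwarzian}
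\mathcal S(g_K\circ\iota)(0)=-6a(K).
\end{equation}

\paragraph*{Composition of obstacles.}
For obstacles $A,A'$, let $A\cdot A'$ be the closure of $\HH\setminus\psi_A(\HH\setminus A')$, so that $\psi_{A\cdot A'}=\psi_A\circ\psi_{A'}$. The chain rule, and the conformal invariance and restriction property of the loop measure, give
\begin{equation}\label{eqn::cocycle}
q(A\cdot A')=q(A)q(A'),\qquad \mm(K,A\cdot A')=\mm(K,A)+\mm(\psi_A^{-1}K,A').
\end{equation}

\paragraph*{Slit flow.}
The vector field $z^3-z$ generates the semigroup
\[\varphi_t(z)=\frac{z}{\sqrt{e^{2t}-(e^{2t}-1)z^2}},\qquad t\ge0.\]
We have $\varphi_t=\psi_{\Gamma_t}$ for the slit $\Gamma_t=\{\ii y:y\ge(e^{2t}-1)^{-1/2}\}\cup\{\infty\}$. If $K$ avoids $\Gamma_t$, then
\begin{equation}\label{eqn::slit}
q(\Gamma_t)=e^{-4t},\qquad \mm(K,\Gamma_t)=\int_0^ta(\varphi_s^{-1}K)\,\ud s.
\end{equation}
The first formula holds because $\varphi_t'(\pm1)=e^{2t}$. For the second, note that $\iota(\Gamma_t)$ is a vertical segment at $0$ with Loewner time $u=(e^{2t}-1)/4$. By the Schwarzian formula for the loop measure (\cite{LSW03, LW04}, recalled in~\cite[Lemma~2.3]{HWY}), $\mm(K,\Gamma_t)$ is continuously differentiable in $u$, with derivative $-\frac13\mathcal S(g_K\circ\iota)(0)=2a(K)$ at $u=0$. So its derivative in $t$ at $0$ is $a(K)$. By~\eqref{eqn::cocycle}, its derivative at $s$ is $a(\varphi_s^{-1}K)$.

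\begin{lemma}\label{lem::Dirac}
Let $\mu$ be an invariant law. If $a$ is $\mu$-almost surely constant, then $\mu$ is the Dirac mass at a lens.
\end{lemma}
\begin{proof}
Fix a rational $u$ with $|u|>1$, and choose $M\in\mathcal M$ with $M(u)=\infty$. The maps $g_{MK}\circ M$ and $g_K$ differ by a M\"obius transformation. By~\eqref{eqn::Schwarzian}, $a(MK)$ is therefore a fixed nonzero multiple of $\mathcal Sg_K(u)$. By invariance, $\mathcal Sg_K(u)$ is almost surely constant, simultaneously for all such $u$. These values determine $\mathcal Sg_K$ near infinity, hence $g_K$, hence $K$. So $\mu$ is the Dirac mass at a hull preserved by $\mathcal M$. The orbits of $\mathcal M$ in $\HH$ are the circular arcs from $-1$ to $1$, so this hull is a lens.
\end{proof}

\subsection{Effect of a distant hull}

\begin{lemma}\label{lem::distant}
Fix $R\ge1$. Let $L\in\K$ and suppose that $\delta=\eps\,\rad(L)$ is small enough in terms of $R$. Then there is a conformal map $\psi:\HH\to\HH\setminus J_\eps L$, fixing $\pm1$ and not depending on $R$, such that
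\[|\psi(z)-\varphi_{\eps^2a(L)}(z)|\le C_R\,\delta^3\qquad\text{for }z\in\HH,\ |z|\le R.\]
\end{lemma}
\begin{proof}
Put $t=\eps^2a(L)\le\delta^2$. The map $\tilde\psi=J_\eps\circ g_L^{-1}\circ J_\eps$ sends $\HH$ onto $\HH\setminus J_\eps L$. By~\eqref{eqn::Nevanlinna}, for $|z|\le2R$,
\[\tilde\psi(z)=z\Big(1-\eps^2z^2\int\frac{\sigma_L(\ud x)}{1+\eps xz}\Big)^{-1}=z+tz^3+O_R(\delta^3).\]
Thus the preimages of $\pm1$ are $\pm(1-t)+O(\delta^3)$. Let $\ell$ be the real affine map that sends $\pm1$ to these points, and put $\psi=\tilde\psi\circ\ell$. Then $\psi(z)=z+t(z^3-z)+O_R(\delta^3)$, while $\varphi_t(z)=z+t(z^3-z)+O_R(t^2)$.
\end{proof}

In particular $\psi(K)\to K$ for every fixed hull $K$ as $\delta\to0$. By bounded convergence, for every invariant law $\mu$ and every bounded continuous $F$,
\begin{equation}\label{eqn::order0}
\mu^{J_\eps L}[F]\to\mu[F]\qquad\text{uniformly as }\eps\,\rad(L)\to0.
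\end{equation}
For the next order we need functions that are smooth along the slit flow.

\paragraph*{Test functions.}
Let $\Lip_R$ be the set of bounded Lipschitz functions on $\K$ that vanish outside $\K_R$. Since $\K_R$ is open, these functions determine finite signed measures on $\K_R$. Hulls are connected, so every $K\notin\K_{R+1}$ has a point of modulus $R+1$. Hence, for any map $\psi$ as above or any $\psi=\varphi_s$,
\begin{equation}\label{eqn::support}
|\psi(z)-z|\le1\text{ for }|z|\le R+1\quad\Longrightarrow\quad\psi(K)\notin\K_R\text{ for all }K\notin\K_{R+1}.
\end{equation}
Fix $s_R>0$ such that, for $s\le s_R$, the map $\varphi_s$ is $2$-Lipschitz on $\{|z|\le R+2\}$ and moves these points by at most $1$. For $F_0\in\Lip_R$ and $\theta\in C_c^\infty((0,s_R))$, set
\begin{equation}\label{eqn::test}
F=\int\theta(s)\,F_0\circ\varphi_s\,\ud s,\qquad DF=-\int\theta'(s)\,F_0\circ\varphi_s\,\ud s.
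\end{equation}
Both lie in $\Lip_{R+1}$ by~\eqref{eqn::support}. A \emph{test function} is a finite linear combination of such functions $F$. Since $F\circ\varphi_t=\int\theta(s-t)F_0\circ\varphi_s\,\ud s$, we have
\begin{equation}\label{eqn::Taylor}
\|F\circ\varphi_t-F-t\,DF\|_\infty=O(t^2)\qquad\text{as }t\downarrow0.
\end{equation}
In particular, $D$ is a well-defined linear map on test functions. Letting $\theta$ concentrate at $0$, we see that every $F_0\in\Lip_R$ is a uniform limit of test functions in $\Lip_{R+1}$.

\begin{lemma}\label{lem::order2}
Fix an invariant law $\mu$, a test function $F$, and $R>1$. Uniformly in $L\in\K_R$,
\[\mu^{J_\eps L}[F]=\mu[F]+\eps^2a(L)\,\mu[DF]+O(\eps^3),\qquad\text{as }\eps\to0.\]
\end{lemma}
\begin{proof}
We may enlarge $R$ so that $F\in\Lip_R$. Take $\psi$ from Lemma~\ref{lem::distant} and put $t=\eps^2a(L)$. For small $\eps$, both $F(\psi K)$ and $F(\varphi_tK)$ vanish when $K\notin\K_{R+1}$, by~\eqref{eqn::support}. When $K\in\K_{R+1}$, the hulls $\psi K$ and $\varphi_tK$ are at distance $O(\eps^3)$. Thus $\|F\circ\psi-F\circ\varphi_t\|_\infty=O(\eps^3)$. Now apply~\eqref{eqn::Taylor} and integrate against $\mu$.
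\end{proof}

\subsection{Ward identity for commuting hulls}

In this subsection $\mu_1$ and $\mu_2$ commute. Choose $\eps_k$-couplings $\QQ_k$ with $\QQ_k[\eps_k\rad(L)\le1/k]>0$. Then $\eps_k\le1/k$. Let $\nu_1^k$ and $\nu_2^k$ be the laws of $K$ and $L$ under $\QQ_k$. We do not know that these laws are tight, but the following weaker statement suffices.

\begin{lemma}\label{lem::marginals}
There are numbers $\tau_k$, positive for large $k$, such that $\nu_j^k[F]/\tau_k\to\mu_j[F]$ for $j=1,2$ and every bounded continuous $F$ with bounded support.
\end{lemma}
\begin{proof}
Let $F,G\ge0$ be such functions. Conditioning on $L$, or on $K$, and using~\eqref{eqn::order0}, we get
\begin{equation}\label{eqn::twoways}
\nu_2^k[G]\big(\mu_1[F]+o(1)\big)=\QQ_k[F(K)G(L)]=\nu_1^k[F]\big(\mu_2[G]+o(1)\big).
\end{equation}
Fix one such function $F_*\ge0$ with $\mu_1[F_*]>0$ and $\mu_2[F_*]>0$, and put $\tau_k=\nu_1^k[F_*]/\mu_1[F_*]$. For large $k$, \eqref{eqn::order0} shows that the conditional expectation of $F_*(K)$ given $L$ is positive on the event $\{\eps_k\rad(L)\le1/k\}$. Hence $\tau_k>0$. Taking $F=F_*$ in~\eqref{eqn::twoways} gives the claim for $j=2$. Taking then $G=F_*$ gives it for $j=1$. Signed functions follow by linearity.
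\end{proof}

We say that an invariant law $\mu$ satisfies the \emph{$(\cc,h)$-Ward identity} if
\begin{equation}\label{eqn::Ward}
\mu[DF]=\mu\Big[\Big(\frac{\cc}{2}a+4h\Big)F\Big]\qquad\text{for every test function }F.
\end{equation}

\begin{proposition}\label{prop::Ward}
If one of $\mu_1,\mu_2$ is not a Dirac mass, then the other satisfies a Ward identity. If neither is a Dirac mass, then they satisfy Ward identities with the same $\cc$.
\end{proposition}
\begin{proof}
Let $F,G$ be test functions with $\mu_1[F]=\mu_2[G]=0$. Conditioning on $L$ and using Lemma~\ref{lem::order2}, we have
\[\QQ_k[F(K)G(L)]=\eps_k^2\,\mu_1[DF]\,\nu_2^k[aG]+O(\eps_k^3)\,\nu_2^k[|G|].\]
Conditioning on $K$ instead, we have
\[\QQ_k[F(K)G(L)]=\eps_k^2\,\nu_1^k[aF]\,\mu_2[DG]+O(\eps_k^3)\,\nu_1^k[|F|].\]
Divide by $\eps_k^2\tau_k$ and let $k\to\infty$. Lemma~\ref{lem::marginals} gives
\begin{equation}\label{eqn::key}
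\mu_1[DF]\,\mu_2[aG]=\mu_1[aF]\,\mu_2[DG].
\end{equation}

This identity is symmetric in the two laws, so we may assume that $\mu_2$ is not a Dirac mass. We claim that there is a test function $G$ with $\mu_2[G]=0$ and $\mu_2[aG]\ne0$. Otherwise the linear functional $G\mapsto\mu_2[aG]$ would be a multiple of $G\mapsto\mu_2[G]$. Since test functions determine measures, $a$ would then be almost surely constant, contradicting Lemma~\ref{lem::Dirac}. With this $G$, define
\[\cc=2\mu_2[DG]/\mu_2[aG].\]
By~\eqref{eqn::key}, the linear functional $F\mapsto\mu_1[DF-\frac{\cc}{2}aF]$ vanishes whenever $\mu_1[F]=0$. It therefore equals $4h_1\mu_1[F]$ for some $h_1\in\R$. This is~\eqref{eqn::Ward} for $\mu_1$.

If $\mu_1$ is not a Dirac mass either, choose $F$ with $\mu_1[F]=0$ and $\mu_1[aF]\ne0$. Then $\mu_1[DF]=\frac{\cc}{2}\mu_1[aF]$. So~\eqref{eqn::key} gives $\mu_2[DG]=\frac{\cc}{2}\mu_2[aG]$ for all $G$ with $\mu_2[G]=0$, and we conclude as before.
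\end{proof}

\section{Proof of Proposition~\ref{prop::charge}}
\label{sec::charge}

We first integrate the Ward identity along the slit flow, and then pass to general obstacles.

\begin{lemma}\label{lem::slits}
If an invariant law $\mu$ satisfies the $(\cc,h)$-Ward identity, then~\eqref{eqn::restriction} holds for $A=\Gamma_t$ and every $t>0$.
\end{lemma}
\begin{proof}
Put $w=\frac{\cc}{2}a+4h$. This function is continuous, and it is bounded on each $\K_R$. For $F_0\in\Lip_R$, the functions $s\mapsto\mu[F_0\circ\varphi_s]$ and $s\mapsto\mu[w\cdot(F_0\circ\varphi_s)]$ are continuous on $[0,s_R]$. By~\eqref{eqn::test} and~\eqref{eqn::Ward}, the second is the distributional derivative of the first. Thus
\begin{equation}\label{eqn::integrated}
\mu[F_0\circ\varphi_t]-\mu[F_0]=\int_0^t\mu[w\cdot(F_0\circ\varphi_s)]\,\ud s,\qquad t\le s_R.
\end{equation}
As functions of $F_0$, both sides are finite signed measures on $\K_R$. So~\eqref{eqn::integrated} holds for all bounded Borel $F_0$ that vanish outside $\K_R$.

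Consider the semigroup
\[T_tF=(F\circ\varphi_t)\exp\Big(-\int_0^tw\circ\varphi_s\,\ud s\Big).\]
If $G$ is bounded and continuous with bounded support, then~\eqref{eqn::integrated} and bounded convergence give
\[\mu[T_sG]=\mu[G\circ\varphi_s]-s\,\mu[wG]+o(s)=\mu[G]+o(s),\qquad\text{as }s\downarrow0.\]
This applies to $G=T_tF$ when $F\in\Lip_R$ and $t\le s_R$. Hence the continuous function $t\mapsto\mu[T_tF]$ has zero right derivative, and
\begin{equation}\label{eqn::invariance}
\mu[T_tF]=\mu[F],\qquad t\le s_R.
\end{equation}
As before, this extends to bounded Borel $F$ that vanish outside $\K_R$.

Now fix any $t>0$, and let
\[E_R=\{K:K\cap\Gamma_t=\emptyset,\text{ and }\varphi_s^{-1}K\in\K_R\text{ for all }s\in[0,t]\}.\]
If $F\ge0$ is bounded, Borel and zero outside $E_R$, then $T_sF$ is bounded and zero outside $\K_R$ for every $s\le t$. Finitely many applications of~\eqref{eqn::invariance} give $\mu[T_tF]=\mu[F]$. By~\eqref{eqn::slit}, this reads
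\[\mu[F]=\int F(K)\exp\Big(-\int_0^tw(\varphi_s^{-1}K)\,\ud s\Big)\mu^{\Gamma_t}(\ud K)=q(\Gamma_t)^h\int F(K)\,e^{-\frac{\cc}{2}\mm(K,\Gamma_t)}\mu^{\Gamma_t}(\ud K).\]
As $R\to\infty$, the sets $E_R$ increase to $\{K\cap\Gamma_t=\emptyset\}$, which carries $\mu^{\Gamma_t}$. This gives~\eqref{eqn::restriction}.
\end{proof}

\begin{lemma}\label{lem::obstacles}
If an invariant law $\mu$ satisfies~\eqref{eqn::restriction} for all the slits $\Gamma_t$, then it satisfies~\eqref{eqn::restriction} for all obstacles.
\end{lemma}
\begin{proof}
Call an obstacle good if~\eqref{eqn::restriction} holds for it. The class of good obstacles is preserved by $\mathcal M$, and by~\eqref{eqn::cocycle} it is closed under composition.

\emph{Step 1: limits of good obstacles are good.} Write $A_n\to A$ if all these obstacles avoid one open neighborhood $N$ of $I$, every compact subset of $\HH\setminus A$ avoids $A_n$ for large $n$, and every point of $\HH\cap\partial A$ is a limit of points of $A_n$. This is Carath\'eodory convergence. By the kernel theorem and reflection across $I$, we then have $\psi_{A_n}\to\psi_A$ locally uniformly in $\HH$ and uniformly on a complex neighborhood of $I$. Hence $q(A_n)\to q(A)$, and $\mu^{A_n}\to\mu^A$ weakly.

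Let $V$ be a relatively open subset of $\HH\cup\R$ whose closure is a compact subset of $(\HH\setminus A)\cup N$. For large $n$, the distance from $V$ to $A_n$ is at least some $\eta>0$. The loops in $\HH$ that meet $V$ and have diameter at least $\eta$ have finite mass. So $\mm(K,A_n)$ is bounded uniformly in $K\subset V$ and large $n$.

We claim that $\mm(K,A_n)\to\mm(K,A)$ for every hull $K\subset V$. A loop that avoids $A$ avoids $A_n$ for large $n$. Almost every loop that meets both $K$ and $A$ contains a closed curve surrounding some point of $\HH\cap\partial A$, because Brownian motion surrounds its starting point immediately. Such a loop meets $A_n$ for large $n$, since $A_n\cup\R\cup\{\infty\}$ is connected. The claim follows by dominated convergence.

Suppose that all $A_n$ are good. For bounded continuous $F$ that vanish outside the open set $\{K\subset V\}$, we may now pass to the limit in $q(A_n)^h\mu^{A_n}[F]=\mu[Z(\cdot,A_n)F]$. An increasing sequence of such open sets exhausts $\{K\cap A=\emptyset\}$, so $A$ is good.

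\emph{Step 2: slits are good.} The coordinate $\zeta=\log\frac{z-1}{z+1}$ maps $\HH$ onto the strip $\{0<\mathrm{Im}\,\zeta<\pi\}$ and $(-1,1)$ onto its top line. In this coordinate, $\mathcal M$ acts by real translations, and $\varphi_t^{-1}$ is the flow of $2\coth(\zeta/2)$. A simple curve that enters the strip from its bottom line is generated by the Loewner equation
\[\partial_t\zeta_t=2\coth\big((\zeta_t-U_t)/2\big)\]
with a continuous real driving function $U$. Approximate $U$ uniformly by step functions. The obstacles they generate are finite compositions of translates of the slits $\Gamma_t$, so they are good. They converge to the given curve in the sense of Step~1, by continuity of the Loewner flow in the driving function. Hence the curve is good.

\emph{Step 3: all obstacles are good.} Consider the obstacle lying beyond a chord that joins $-1-\eta$ and $1+\eta$, where $\eta>0$. It is the limit of the initial segments of that chord, so it is good. For a general obstacle $A$, take $\eta$ small, and let $V_n\uparrow\HH$ be the domains under circular arcs with endpoints $\pm(1+\eta)$. The closures of $\HH\setminus\psi_A(V_n)$ lie beyond chords, so they are good by the same argument, and they converge to $A$.
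\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop::charge}]
Say that $\mu_2$ is not a Dirac mass; the other case is identical. By Proposition~\ref{prop::Ward} and Lemma~\ref{lem::slits}, $\mu_1^{\Gamma_t}$ is absolutely continuous with respect to $\mu_1$ for every $t$. If $\mu_1$ were a Dirac mass, it would sit at a lens by Lemma~\ref{lem::Dirac}. This is impossible, because a lens meets $\Gamma_t$ for large $t$. So neither law is a Dirac mass. Proposition~\ref{prop::Ward} now gives Ward identities with a common $\cc$, and Lemmas~\ref{lem::slits} and~\ref{lem::obstacles} finish the proof.
\end{proof}

\section{Proof of Proposition~\ref{prop::classification} and Theorem~\ref{thm::hulls}}
\label{sec::classification}

\subsection{The bound on the central charge}

We use the following theorem of Sheffield and Werner~\cite[Theorem~1.5]{SW12}; see~\cite{Lup19} for the normalization. If $\cc>1$, then the Brownian loop soup of intensity $\cc/2$ in a simply connected domain almost surely has a single cluster. That is, any two of its loops are joined by a finite chain of intersecting loops.

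\begin{lemma}\label{lem::barrier}
There is no $(\cc,h)$-restriction measure with $\cc>1$.
\end{lemma}
\begin{proof}
Suppose that $\mu$ is one. Taking total masses in~\eqref{eqn::restriction} gives
\begin{equation}\label{eqn::mass}
\mu[Z(\cdot,A')]=q(A')^h\qquad\text{for every obstacle }A'.
\end{equation}
Let $V\subset\HH$ be the domain under a circular arc from $-2$ to $2$. Put $U=\HH\setminus\overline V$, and let the obstacle $B$ be the closure of $U$. Let $A\subset B$ be the obstacle $\{|z|\ge R\}$. Since no hull equals $I$, we can take the arc so low, and then $R$ so large, that
\[p:=\mu[K\cap B\ne\emptyset,\ K\cap A=\emptyset]>0.\]

Sample a loop soup of intensity $\cc/2$ in $U$, and write $\E$ for its expectation. Its loops of spherical diameter at least $\delta$ form a Poisson process whose intensity $\Lambda$ is a finite measure. Let $C_\delta$ be the union of $A$ and of those loops of this process that are chained to $A$ within the process. Let $A_\delta$ be the obstacle whose complement in $\HH$ is the component of $\HH\setminus C_\delta$ containing $V$. Then $A\subset A_\delta\subset B$, and $A_\delta$ grows as $\delta\downarrow0$. We make two observations.

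First, any fixed $z\in U$ is almost surely surrounded by a loop of the soup. That loop is chained to $A$, since there is a single cluster. So $z\in A_\delta$ for small $\delta$. Almost every Brownian loop or excursion that meets $B$ enters $U$. By Fubini's theorem, $q(A_\delta)\downarrow q(B)$ almost surely, and $\mm(K,A_\delta)\uparrow\mm(K,B)$ almost surely for each hull $K$ that avoids $B$. Therefore
\begin{equation}\label{eqn::barrier1}
\E[q(A_\delta)^h]\to q(B)^h,\qquad\text{and}\qquad\E[Z(K,A_\delta)]\uparrow Z(K,B)\quad\text{if }K\cap B=\emptyset.
\end{equation}

Second, the collection of loops that make up $C_\delta$ has the law
\[\sum_{n\ge0}\frac1{n!}\one_{\{\ell_1,\ldots,\ell_n\text{ are chained to }A\}}\exp\big(-\Lambda[\ell\text{ meets }A\cup\ell_1\cup\cdots\cup\ell_n]\big)\,\Lambda(\ud\ell_1)\cdots\Lambda(\ud\ell_n),\]
where the chains use only $\ell_1,\ldots,\ell_n$. Fix a hull $K$ that avoids $A$. The same expression, with $\Lambda$ restricted to the loops that avoid $K$, also has total mass one. Comparing the two expressions, we find
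\[\E\Big[\one_{\{C_\delta\cap K=\emptyset\}}\exp\big(\Lambda[\ell\text{ meets both }C_\delta\text{ and }K]\big)\Big]=1.\]
If $K$ avoids $C_\delta$, then it avoids $A_\delta$, and the exponent is at most $\frac{\cc}{2}\mm(K,A_\delta)$. Therefore
\begin{equation}\label{eqn::barrier2}
\E[Z(K,A_\delta)]\ge1\qquad\text{if }K\cap A=\emptyset.
\end{equation}

Combining~\eqref{eqn::mass}, \eqref{eqn::barrier1} and~\eqref{eqn::barrier2}, we obtain
\[q(B)^h=\lim_{\delta\to0}\int\E[Z(K,A_\delta)]\,\mu(\ud K)\ge\mu[Z(\cdot,B)]+p=q(B)^h+p,\]
which is a contradiction.
\end{proof}

\subsection{Uniqueness}

Let $\mathcal U$ be the set of injective holomorphic self-maps $f$ of the unit disc $\U$ that have real Taylor coefficients and satisfy $f(0)=0$ and $f'(0)>0$. An independent factor can be cancelled in this semigroup.

\begin{lemma}\label{lem::cancel}
Fix a probability measure $\varpi$ on $\mathcal U$. A finite measure $\pi$ on $\mathcal U$ is determined by the image of $\pi\otimes\varpi$ under $(f,g)\mapsto f\circ g$.
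\end{lemma}
\begin{proof}
Fix $N$, and let $v(f)\in[-1,1]^N$ list the coefficients of $z,\ldots,z^N$ in $f$. Then $v(f\circ g)=T_gv(f)$, where the entry $(n,k)$ of the matrix $T_g$ is the coefficient of $z^n$ in $g(z)^k$. This matrix is triangular, its entries lie in $[-1,1]$, and its diagonal entries $g'(0)^n$ are positive. For every $m\ge1$,
\[\iint v(f\circ g)^{\otimes m}\,\pi(\ud f)\varpi(\ud g)=\Big(\int T_g^{\otimes m}\varpi(\ud g)\Big)\int v(f)^{\otimes m}\pi(\ud f).\]
The matrix in parentheses is triangular in the lexicographic order and has positive diagonal, so it is invertible. Hence the image measure determines the mass of $\pi$ and all mixed moments of the Taylor coefficients under $\pi$. These coefficients are bounded, so their moments determine $\pi$.
\end{proof}

Suppose that $\mu_j$ is a $(\cc,h_j)$-restriction measure for $j=1,2$. As in~\cite{KL07}, define
\[M_\eps(\ud K,\ud L)=Z(K,J_\eps L)\,\mu_1(\ud K)\mu_2(\ud L).\]
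Conformal invariance of the loop measure gives $Z(K,J_\eps L)=Z(L,J_\eps K)$. So~\eqref{eqn::restriction} yields two disintegrations:
\begin{equation}\label{eqn::M}
M_\eps(\ud K,\ud L)=q(J_\eps L)^{h_1}\mu_2(\ud L)\,\mu_1^{J_\eps L}(\ud K)=q(J_\eps K)^{h_2}\mu_1(\ud K)\,\mu_2^{J_\eps K}(\ud L).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop::classification}]
By Lemma~\ref{lem::barrier} we have $\cc\le1$. Let $\kappa\in(0,4]$ correspond to $\cc$. The law $\lambda=\mu_{\kappa,0}$ of the hull of chordal $\SLE_\kappa$ is a $(\cc,\mathfrak b)$-restriction measure, with $\mathfrak b=(6-\kappa)/(2\kappa)>0$. Write $J=J_{1/2}$. Apply~\eqref{eqn::M} to the pair $(\mu,\lambda)$ and integrate out $K$:
\begin{equation}\label{eqn::probe}
\int\tilde\mu(\ud K)\,\lambda^{JK}(\ud L)=q(JL)^h\lambda(\ud L),\qquad\text{where }\tilde\mu(\ud K)=q(JK)^{\mathfrak b}\mu(\ud K).
\end{equation}
We have $0<q(JK)<1$ for every hull $K$. So the left side has mass less than one, and this forces $h>0$.

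It remains to show that $(\cc,h)$ determines $\mu$, because $\mu_{\kappa,\rho}$ is a restriction measure with the same parameters. Let $\Sigma=\mathbb C\setminus\{x\in\R:|x|\ge1\}$, and let $\chi:\Sigma\to\U$ be the conformal map with $\chi(0)=0$ and $\chi'(0)>0$. We encode both hulls in $\mathcal U$.
\begin{itemize}
\item By reflection, $\psi_{JK}$ extends to an injective holomorphic self-map of $\Sigma$ that fixes $0$. Put $\mathsf f_K=\chi\circ\psi_{JK}\circ\chi^{-1}\in\mathcal U$. The map $K\mapsto\mathsf f_K$ is a Borel injection.
\item If $L$ is the hull under a chord, then this chord and its mirror image bound a Jordan domain $\Omega_L\subset\Sigma$ that contains $0$. Let $\mathsf g_L\in\mathcal U$ be the conformal map from $\U$ onto $\chi(\Omega_L)$.
\end{itemize}
Since $\psi_{JK}(\Omega_L)=\Omega_{\psi_{JK}(L)}$, we have $\mathsf g_{\psi_{JK}(L)}=\mathsf f_K\circ\mathsf g_L$. Thus~\eqref{eqn::probe} says that the distribution of $\mathsf f_K\circ\mathsf g_L$ under $\tilde\mu\otimes\lambda$ equals that of $\mathsf g_L$ under $q(JL)^h\lambda(\ud L)$. The latter depends only on $(\cc,h)$. By Lemma~\ref{lem::cancel}, so does the distribution of $\mathsf f_K$ under $\tilde\mu$. This determines $\tilde\mu$, and hence $\mu$.
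\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::hulls}]
If both laws are Dirac masses, then they sit at lenses by Lemma~\ref{lem::Dirac}. Otherwise, Propositions~\ref{prop::charge} and~\ref{prop::classification} give the second alternative. The two laws have the same $\kappa$ because they have the same $\cc$.

Conversely, let $\mu_j=\mu_{\kappa,\rho_j}$. Since $h_1>0$, \eqref{eqn::M} shows that $M_\eps$ has mass in $(0,1]$ and that its normalization is an $\eps$-coupling. The law of $L$ under this coupling is equivalent to $\mu_2$. So~\eqref{eqn::apart} holds once $\eps$ is small enough.
\end{proof}

\section{Proof of Theorem~\ref{thm::main}}
\label{sec::main}

We need to deduce~\eqref{eqn::apart} from the existence of many curves. The point is that, among many curves bordering one domain, some two are conformally far apart. We refer to~\cite[Chapter~4]{Ahl73} for extremal distance.

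\begin{lemma}\label{lem::far}
For every $T>0$ there is $n_0$ with the following property. Among any $n\ge n_0$ disjoint closed boundary arcs of a Jordan domain, there are two whose extremal distance in the domain is at least $T$.
\end{lemma}
\begin{proof}
Choose three boundary points, outside the arcs, that split the arcs into three groups of at least $\lfloor n/3\rfloor$ each. Map the domain onto $\U$ so that these points go to the cube roots of unity. Each open third of the circle then contains an arc of length at most $\eta=2\pi/(3\lfloor n/3\rfloor)$. Pick a point on each of these three arcs.

Three points at pairwise angular distances less than $2\pi/3$ lie in an arc of length less than $2\pi/3$, and such an arc cannot meet all three thirds. So two of our points are at Euclidean distance at least $\sqrt3$. When $\eta<1/2$, their arcs are separated by a round annulus with radii $\eta$ and $1$. The extremal distance between these arcs is then at least $\frac1{2\pi}\log(1/\eta)$.
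\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::main}]
The implication (1)$\Rightarrow$(2) is the existence of multichordal $\SLE_\kappa$ for $\kappa\in(0,4]$~\cite{KL07, PW19} and of geodesic multichords for $\kappa=0$~\cite{PW24}. The implication (2)$\Rightarrow$(3) is trivial. Assume (3), and let $\mu$ be the law of the hull under a chord sampled from $\PP(\HH;-1,1)$. This is an invariant law.

We first show that $\mu$ commutes with itself. Fix $\delta>0$. There is $T<\infty$ such that, for all $\eps$ and $L$,
\begin{equation}\label{eqn::Teich}
\text{if the extremal distance from $I$ to $J_\eps L$ in $\HH\setminus J_\eps L$ is at least $T$, then }\eps\,\rad(L)\le\delta.
\end{equation}
Indeed, if $\eps\,\rad(L)>\delta$, then reflection in $\R$ gives a ring domain that separates $\{-1,0\}$ from $\infty$ and from a point of modulus less than $1/\delta$. Teichm\"uller's theorem bounds the modulus of such a ring in terms of $\delta$.

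Take $n\ge n_0(T)$ for which there is a multichordal version $(\gamma^1,\ldots,\gamma^n)$ with the unnested link pattern. One component $\Omega_0$ of the complement of the chords is a Jordan domain with all $n$ chords on its boundary. By Lemma~\ref{lem::far}, there are fixed indices $i\ne j$ such that the event
\[E=\{\text{the extremal distance between $\gamma^i$ and $\gamma^j$ in $\Omega_0$ is at least }T\}\]
has positive probability. Condition on the other $n-2$ chords, and let $\Omega_{ij}$ be the component of their complement in which $\gamma^i$ and $\gamma^j$ run. Almost surely, the conditional law of $(\gamma^i,\gamma^j)$ has the resampling property in $\Omega_{ij}$. Fix a realization of the other chords for which this holds and for which $E$ has positive conditional probability.

Map $\Omega_{ij}$ onto $\HH$ so that the boundary arcs cut off by $\gamma^i$ and $\gamma^j$ become $I$ and $J_\eps I$. The regions cut off by the two chords become $K$ and $J_\eps L$ with $K,L\in\K$. By conformal invariance of $\PP$, the law of $(K,L)$ is an $\eps$-coupling of $\mu$ with itself. Every path from $I$ to $J_\eps L$ contains a crossing between the two chords. So on $E$ the hypothesis of~\eqref{eqn::Teich} holds, and~\eqref{eqn::apart} follows.

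We can now apply Theorem~\ref{thm::hulls}. Note that $\PP(\HH;-1,1)$ is invariant under $\iota(z)=-1/z$, which exchanges the endpoints. If $\mu$ is the Dirac mass at a lens, then the chord is a circular arc preserved by $\iota$. It is therefore the unit semicircle, and $\PP$ is $\SLE_0$.

Otherwise $\mu=\mu_{\kappa,\rho}$, so the chord is $\SLE_\kappa(\rho)$ with $\kappa\in(0,4]$. We must show that $\rho=0$. The image of $\mu$ under $z\mapsto-\bar z$ is a restriction measure with the same parameters, so it equals $\mu$ by Proposition~\ref{prop::classification}. Composing with $\iota$, we see that the law of the chord is invariant under the reflection $z\mapsto1/\bar z$ in the geodesic. In $(\HH;0,\infty)$, this means that its driving function $W$ has the law of $-W$. On the other hand, the equations of $\SLE_\kappa(\rho)$ give
\[W_t=\sqrt\kappa B_t-\frac\rho2V_t,\qquad V_t=\int_0^t\frac{2\,\ud s}{V_s-W_s}>0,\]
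where $B$ is a standard Brownian motion and $V$ is the position of the force point. If $\rho\ne0$, then $W_1-\sqrt\kappa B_1$ has a fixed sign, so $\E[\arctan W_1]\ne0$. This contradicts the symmetry of $W$. Hence $\rho=0$, and $\PP$ is $\SLE_\kappa$.
\end{proof}

We end with two questions that this article does not settle. First, the proof uses couplings in a sequence of degenerating $4$-polygons. We do not know whether a two-curve version in a single $4$-polygon already forces SLE. Second, multichordal $\SLE_\kappa$ also exists for $\kappa\in(4,8)$, where the curves touch the boundary and each other. In that range $\mu^A$ charges hulls that touch $A$, so~\eqref{eqn::restriction} can describe only a part of it, and the argument of Section~\ref{sec::classification} does not apply. It is natural to ask whether resampling still determines the outer boundaries of the curves.

\end{document}
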